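\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,width=15.1cm,height=22.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tN}{\widetilde N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{length}
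\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{Counting nodal hypersurfaces with templates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Severi degrees of toric surfaces can be computed from tropical curves, and in
many cases from combinatorial pieces called templates. We give a template
formula for the number of $\delta$-nodal hypersurfaces in a toric variety of
any dimension. It is exact for every $\delta$ and every polarization, allows
the variety to be singular, and involves no signs. The weight of a template is
local and grows at most exponentially in its number of nodes.

It follows that the generating polynomial of the Severi degrees has no zeros
in a disc that is independent of the polarization, and that G\"ottsche's
universal power series converge in every dimension. We also show that, at
small positive density, the nodes are tropically equidistributed.
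\end{abstract}

\maketitle

\section{Introduction}

A \emph{node} of a hypersurface is a singular point with nondegenerate
Hessian. Let $P\subset\RR^n$ be an $n$-dimensional lattice polytope. The
\emph{Severi degree} $N^{P,\delta}$ counts the hypersurfaces of $(\CC^*)^n$
with $\delta$ nodes in a general $\delta$-dimensional linear system of Laurent
polynomials supported on $P$ (Definition~\ref{def:severi}). We collect these
numbers in the \emph{Severi polynomial}
\[
N^P(t)=\sum_{\delta\ge0}N^{P,\delta}t^\delta .
\]

For $n=2$ a great deal is known. The Severi degrees of the plane satisfy the
recursion of Caporaso and Harris~\cite{CH}, and those of any polygon are
weighted counts of tropical curves by Mikhalkin's theorem~\cite{Mi}. Fomin and
Mikhalkin~\cite{FM} cut the floor diagram of a plane curve into
\emph{templates}. This writes the Severi degree as a sum, over non-overlapping
placements of templates, of products of nonnegative weights. Block and
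G\"ottsche~\cite{BG} carried the formula over to refined Severi degrees, and
its logarithm was analyzed in~\cite{BCK,Liu}. On an arbitrary surface,
G\"ottsche~\cite{Go} predicted that the counts in a sufficiently ample linear
system are the coefficients of a product of universal power series. This was
proved in~\cite{Tz,KST}.

For $n\ge3$ the universal series still exist, by work of Kazarian~\cite{Ka}
and Rennemo~\cite{Re}. They are constructed as formal series, and they count
hypersurfaces of degree $d$ only when $d$ is large compared with $\delta$. On
the tropical side, Markwig, Markwig, Shaw and Shustin~\cite{MMSS} and
Sinichkin~\cite{Si} recover the leading term in $d$, for fixed $\delta$, from
hypersurfaces whose nodes are far apart. Nodes that come close together are
hard to treat even for $\delta=2$, see~\cite{BrG}.

In this paper we obtain a template formula for all $n$, $P$ and $\delta$. Fix
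a finite set $\cN$ of linear forms $\ZZ^n\to\ZZ$ containing the coordinates.
An \emph{$\cN$-polytope} is an $n$-dimensional lattice polytope whose facets
lie on level sets of forms in $\cN$. Every lattice polytope is an
$\cN$-polytope for some $\cN$, and one $\cN$ serves for all polarizations of a
given toric variety. A \emph{template of order $k\ge1$} is a pair
$\gamma=(\Omega,k)$, where the \emph{support} $\Omega\subset\ZZ^n$ is a
nonempty connected set with at most $C_0k$ elements. Here $C_0$ is a constant
depending on $\cN$, distances are taken in the maximum norm, and points at
distance $1$ are adjacent. Templates are \emph{disjoint} if their supports
are.

\begin{theorem}\label{thm:main}
There is a constant $C=C(\cN)$ such that, for every $\cN$-polytope $P$,
\begin{equation}\label{eq:main}
N^P(t)=\sum_{\{\gamma_1,\dots,\gamma_s\}}\ \prod_{i=1}^s
w_P(\gamma_i)\,t^{k(\gamma_i)},
\end{equation}
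the sum running over all sets of pairwise disjoint templates. The weights are
integers with the following properties.
\begin{enumerate}
\item If $P$ contains the $Ck$-neighborhood of $\Omega$, then $w_P(\Omega,k)$
depends only on $k$ and on $\Omega$ up to translation.
\item $0\le w_P(\Omega,k)\le C^k$ for all $P$, $\Omega$ and $k$.
\end{enumerate}
\end{theorem}

The weights count hypersurfaces with a prescribed tropical behavior
(Definition~\ref{def:weight}). Part~(2) is the hardest statement. B\'ezout's
theorem sees the convex hull of $\Omega$, whose volume can be of order $k^n$,
and gives only $C^k(k!)^{n-1}$. One cannot simply localize that bound to
$\Omega$, because B\'ezout-type estimates fail for analytic maps~\cite{CS}.
Instead we deduce (2) from an exact count on abelian varieties, by an
induction on scales.

Formula~\eqref{eq:main} is the partition function of a lattice gas, and (2)
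leads to a theorem in the spirit of Yang and Lee~\cite{YL}.

\begin{theorem}\label{thm:zerofree}
There is $R=R(\cN)>0$ such that, for every $\cN$-polytope $P$ and all
$|t|\le R$, we have $N^P(t)\ne0$ and $|\log N^P(t)|\le\vol(P)$.
\end{theorem}

Here $\vol$ is Euclidean volume. Neither theorem assumes that the toric
variety is smooth or that the edges of $P$ are long.

\begin{theorem}\label{thm:conv}
In every dimension, all of the universal power series counting nodal
hypersurfaces have positive radius of convergence.
\end{theorem}

As a further application we show in Corollary~\ref{cor:equi} that, when
$\delta$ is a small fixed fraction of $\vol(dP)$, the tropicalized nodes of
all but an exponentially small fraction of the hypersurfaces are evenly spread
over $dP$.

We do not obtain closed formulas for the weights or, when $n\ge3$, for the
universal series. Nor do we find a refinement of the weights by a variable
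$y$, as in~\cite{BG}. Both problems remain open.

In Section~\ref{sec:severi} we define Severi degrees and recall the universal
series. Section~\ref{sec:abelian} treats abelian varieties. In
Section~\ref{sec:templates} we construct the weights and prove
\eqref{eq:main} and Theorem~\ref{thm:main}(1). Section~\ref{sec:bound}
contains the proof of Theorem~\ref{thm:main}(2), and
Section~\ref{sec:properties} draws the consequences. The letters $C$ and $c$
denote positive constants that depend only on $\cN$ and may change from line
to line.

\section{Severi Degrees and Node Polynomials}\label{sec:severi}

\subsection{Severi degrees}
Let $V$ be a finite-dimensional space of sections of a line bundle on a smooth
variety of dimension $n$.

\begin{definition}\label{def:severi}
Let $U\subset V$ have dimension $\delta+1$. A \emph{solution} in $U$ is a pair
$([F],Z)$, where $[F]\in\PP(U)$ and $Z$ is a set of $\delta$ nodes of
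$\{F=0\}$ that impose independent conditions on $U$. The \emph{Severi degree}
$N^\delta(V)$ is the number of solutions in a general $U$, and is $0$ if
$\delta\ge\dim V$. We put $N^{P,\delta}=N^\delta(V_P)$, where $V_P$ is the
space of Laurent polynomials supported on $P$, viewed as functions on the
torus $T=\mathbb G_m^n$.
\end{definition}

For plane curves this is the classical Severi degree. In higher dimension the
independence condition discards families of excess dimension; we do not forbid
singular points outside $Z$.

Once the nodes $x_i$ are ordered, the solutions are exactly the nondegenerate
zeros of the square system $F(x_i)=dF(x_i)=0$. They therefore \emph{persist}
under small perturbations of the equations, by the implicit function theorem
or by Hensel's lemma. In particular no $U$ has more than $N^\delta(V)$
solutions.

\begin{lemma}\label{lem:bezout}
If $L$ is very ample on a smooth projective $n$-fold $X$, then
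\[
N^\delta(H^0(L))\le c_n(J^1L)^\delta/\delta! .
\]
In particular $N^{P,\delta}\le(Cd^n)^\delta/\delta!$ if $P$ lies in a cube of
side $d$.
\end{lemma}

\begin{proof}
The system is a section of the globally generated bundle
$\bigoplus_i\cO(1)\otimes\mathrm{pr}_i^*J^1L$ on $\PP(U)\times X^\delta$. Its
nondegenerate zeros persist for a general section, which has
$c_n(J^1L)^\delta$ zeros. For the last claim take $X=(\PP^1)^n$.
\end{proof}

\subsection{Node polynomials}
Say that $L$ \emph{separates length $\ell$} if $H^0(L)\to H^0(L|_Z)$ is onto
for every subscheme $Z$ of length $\ell$. We use the following result of
Rennemo \cite[Theorem~1.1 and \S1.1.2]{Re}, which builds on \cite[\S5]{Go}.

\begin{theorem}\label{thm:universal}
There are series $f_M\in t\,\QQ[[t]]$, indexed by the monomials $M$ of degree
$n$ in the Chern classes of $T_X$ and $L$, with the following property. For a
line bundle $L$ on a smooth projective $n$-fold $X$, put
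\[
\sum_\delta\tN^\delta(X,L)\,t^\delta=\exp\Big(\sum_M f_M(t)\int_XM\Big).
\]
If $L$ separates length $(n+1)\delta$, then
$N^\delta(H^0(L))=\tN^\delta(X,L)$.
\end{theorem}

The number $\tN^\delta$ is the integral of $c_{n\delta}(L^{[(n+1)\delta]})$
over the closure of the locus of $\delta$ disjoint double points in the
Hilbert scheme. Our hypothesis makes this tautological bundle globally
generated by $H^0(L)$. By Kleiman's transversality theorem~\cite{Kl}, the
integral then counts the solutions, and their nodes avoid any given divisor of
$X$.

The $f_M$ are the \emph{universal series} of Theorem~\ref{thm:conv}. We single
out
\[
f=n!\,f_{c_1(L)^n}=\sum_{k\ge1}f_kt^k,\qquad f_1=(n+1)! .
\]
On an abelian variety with $h^0(L)=d$, the generating function is $e^{df}$.

\begin{example}
For $n=1$, de Jonqui\`eres' formula gives
$N^{[0,d],\delta}=2^\delta\binom{d-\delta}{\delta}$. All zeros of the Severi
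polynomial are real and less than $-1/8$, and $e^f=(1+\sqrt{1+8t})/2$. For
$n=2$ one has $e^{f(t)}=t/q$ at $t=\sum_{a\ge1}a\sigma_1(a)q^a$,
see~\cite{Go,Tz}.
\end{example}

\section{Counting on Abelian Varieties}\label{sec:abelian}

For $\ell=2$ the next statement is due to Debarre, Hulek and
Spandaw~\cite{DHS}, and for $n=2$ to Bauer and Szemberg~\cite{BS}. We use the
degeneration of~\cite{DHS}, together with the classical fact that the
catalecticant of a functional on a scheme of length $\ell$ has rank at most
$\ell$.

\begin{proposition}\label{prop:abelian}
If $d>2^{n-1}\ell$, then a general polarized abelian $n$-fold of type
$(1,\dots,1,d)$ separates length $\ell$.
\end{proposition}

\begin{proof}
The property is open and the moduli space is irreducible. So it suffices to
find one example over the completed algebraic closure $\mathbb K$ of
$\CC((q))$, a field isomorphic to $\CC$. Let $\cO$ be its valuation ring.

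Take a complex elliptic curve $E$, a line bundle $N$ of degree $d$ on $E$, and
$\ZZ$-linearly independent points $a_1,\dots,a_{n-1}\in E$. The family of
\cite[\S\S3--4]{DHS} gives an abelian variety $A=G/\ZZ^{n-1}$ of type
$(1,\dots,1,d)$ over $\mathbb K$; see~\cite{BL} for such quotients. Here $G$
is an extension of $E$ by $\mathbb G_m^{n-1}$ defined over $\CC$, and the
$i$-th period lies over $a_i$. The theta functions of $A$ correspond to
sections $s\in H^0(E,N)$. Over an affine open set $E^\circ\subset E$ on which
$N$ and $G$ are trivial, with fiber coordinates $z$, they are
\[
\theta(s)=\sum_{u\in\ZZ^{n-1}}q^{\|u\|^2}z^u s_u .
\]
Here $\|\cdot\|$ is the Euclidean norm, and $s_u\in\CC[E^\circ]$ is the
pullback of $s$ under translation by $u\cdot a$, written in a trivialization
over $\CC$.

Suppose that a functional $\xi\ne0$ on a subscheme $Z$ of length $\ell$ kills
all $\theta(s)$. Lift $Z$ to $G$ so that the reductions of its points in
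$E(\CC)$ are pairwise either equal or incongruent modulo $\sum\ZZ a_i$. Choose
$E^\circ$ to contain these reductions, and put
\[
\xi_u(b)=q^{\|u\|^2}\xi(z^ub),\qquad b\in\cO[E^\circ].
\]
The $\xi_u$ factor through the image of $\cO[E^\circ]$ in $\cO_Z$, which is a
finite $\cO$-algebra. They tend to $0$ and are not all zero. Scale $\xi$ so
that they are all integral and their reductions $\bar\xi_u$ are not all zero.
Then
\begin{equation}\label{eq:relation}
\sum_u\bar\xi_u(s_u)=0\qquad\text{for all }s\in H^0(E,N).
\end{equation}
Each $\bar\xi_u$ factors through a divisor $D_u$ on $E^\circ$ whose degree is
the rank of the form $(b,b')\mapsto\bar\xi_u(bb')$. By the choice of the lift,
the divisors $D_u+u\cdot a$ are pairwise disjoint.

Let $u,u'$ range over one class modulo $2$, and consider the bilinear form
with blocks
\[
q^{\|u-u'\|^2/4}\,\xi_{(u+u')/2}(bb')
=q^{(\|u\|^2+\|u'\|^2)/2}\,\xi\big(z^{(u+u')/2}bb'\big).
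\]
The right side shows that this form factors through $\cO_Z$, so it has rank at
most $\ell$. The left side shows that it is integral with block diagonal
reduction. Hence $\sum\deg D_u\le\ell$ on each class, and the total degree is
at most $2^{n-1}\ell<d$. A divisor of degree less than $d$ imposes independent
conditions on $H^0(E,N)$. This contradicts~\eqref{eq:relation}.
\end{proof}

Put $\mu=2^{n-1}(n+1)+1$. By Theorem~\ref{thm:universal}, the Severi degrees
of a general abelian $n$-fold of type $(1,\dots,1,d)$ are $[t^\delta]e^{df}$
for all $\delta\le d/\mu$.

\begin{corollary}\label{cor:f}
The series $f$ has positive radius of convergence.
\end{corollary}

\begin{proof}
Let $t(u)$ be the formal solution of $t=ue^{\mu f(t)}$. Lagrange inversion
gives
\[
\mu f(t(u))=\sum_{k\ge1}\frac{u^k}{k}\,[t^k]e^{\mu kf}.
\]
By Lemma~\ref{lem:bezout}, $0\le[t^k]e^{\mu kf}\le((n+1)!\,\mu k)^k/k!\le C^k$.
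So $f(t(u))$ and $t(u)$ converge, and $t'(0)=1$.
\end{proof}

If $g=\sum g_kt^k$ is a convergent real series, then $1-\cos k\theta\le
k^2(1-\cos\theta)$ gives
\begin{equation}\label{eq:circle}
g(t)-\re g(te^{i\theta})\ge(1-\cos\theta)
\Big(g_1t-\sum_{k\ge2}k^2|g_k|t^k\Big)\qquad(t>0).
\end{equation}

\begin{corollary}\label{cor:cube}
There is $t_0>0$ such that, for $0<t\le t_0$,
\[
\limsup_{d\to\infty}\ d^{-n}\log N^{[0,d]^n}(t)\le f(t).
\]
\end{corollary}

\begin{proof}
Let $\Lambda\subset\ZZ^n$ be spanned by $b\mathbf e_i+\mathbf e_{i+1}$, where
$\mathbf e_1,\dots,\mathbf e_n$ is the standard basis and
$\mathbf e_{n+1}=0$. The quotient is cyclic of order $b^n$, and
$\Lambda/b\to\ZZ^n$ as $b\to\infty$. So we can choose $b=d+o(d)$, $b\ge d$,
such that a lattice translate $P$ of $[0,d]^n$ lies in the interior of the
Voronoi cell of $\Lambda$. For real $0<q<1$, the torus
$(\CC^*)^n/q^{2\Lambda}$ has a polarization of type $(1,\dots,1,b^n)$ with
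theta functions
\[
\vartheta_\alpha=\sum_{\beta\in\alpha+\Lambda}
q^{\|\beta\|^2-\|\alpha\|^2}x^\beta .
\]
For $\alpha\in P\cap\ZZ^n$ we have $\vartheta_\alpha\to x^\alpha$ locally
uniformly as $q\to0$. The solutions in a general subspace of $V_P$ thus
persist on these abelian varieties for small $q$, and then on nearby general
ones. Hence $N^{P,\delta}\le[t^\delta]e^{b^nf}$ for $\delta\le b^n/\mu$.

For such $\delta$ and small $t$, Cauchy's estimate and \eqref{eq:circle} give
$N^{P,\delta}t^\delta\le e^{b^nf(t)}$. For larger $\delta$,
Lemma~\ref{lem:bezout} gives $N^{P,\delta}t^\delta\le(Ct)^\delta$.
\end{proof}

\section{Tropical Hulls and Templates}\label{sec:templates}

\subsection{Hulls}
The hyperplanes $\ell=a$, for $\ell\in\cN$ and $a\in\ZZ$, cut $\RR^n$ into
closed $n$-dimensional \emph{cells}. Each cell lies in a unit cube of $\ZZ^n$,
and each $\cN$-polytope is a union of cells. Fix $m$ such that all cells have
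their vertices in $\frac1m\ZZ^n$. A \emph{height function} is a sum
$\phi=\sum_{\ell\in\cN}\phi_\ell\circ\ell$, where each
$\phi_\ell\colon\RR\to\RR$ is convex and piecewise linear, breaks exactly at
the integers, and maps $\ZZ$ into $m(n+1)\ZZ$. The \emph{standard} one has
$\phi_\ell(a)=m(n+1)a^2$ for $a\in\ZZ$.

Fix an $\cN$-polytope $P$ and a height function $\phi$. We work over the field
$K$ of Puiseux series in $q$, and use the basis
$e_\alpha=q^{\phi(\alpha)}x^\alpha$ of $V_P$. The \emph{tropical position}
$\sigma(z)$ of $z\in T(K)$ is the set on which
$\phi(\alpha)+\langle\alpha,\operatorname{val}z\rangle$ attains its minimum
over the real polytope $P$. It is a face of a cell.

Let $T'\to T$ be the isogeny for which $T'$ has character lattice
$\frac1{m(n+1)}\ZZ^n$, and let $H$ be its kernel. On $T'$ we have the
functions
\[
u_\alpha=q^{\phi(\alpha)/(n+1)}x^{\alpha/(n+1)},\qquad
\alpha\in P\cap\tfrac1m\ZZ^n .
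\]
They form a basis of sections of a relatively ample, globally generated line
bundle $\cL$ on the toric degeneration $\cX$ of $T'$ defined by $P$ and
$\phi$. We recall the standard properties of $\cX$.
\begin{itemize}
\item The fiber $\cX_0$ over $q=0$ is reduced, with one component for each
cell in $P$. Two components meet if and only if their cells do.
\item The $e_\alpha$ with $\alpha\in P\cap\frac1{m(n+1)}\ZZ^n$ form a basis of
sections of $\cL^{n+1}$. Both $u_\alpha$ and $e_\alpha$ vanish on the
components whose cells do not contain $\alpha$.
\item $H^i(\cX,\cL^j)=0$ for $i>0$ and $j\ge0$, by Demazure vanishing
\cite[Theorem~9.2.3]{CLS}. The same holds after base change.
\end{itemize}

Let $Z\subset T_K$ be a finite subscheme, with preimage $Z'\subset T'_K$. Put
\[
W(Z)=\{(\xi(e_\alpha))_{\alpha\in P\cap\ZZ^n}:\xi\in\cO_Z^\vee\},\qquad
W'(Z)=\{(\xi(u_\alpha))_\alpha:\xi\in\cO_{Z'}^\vee\},
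\]
and let $\overline W(Z)$ and $\overline W{}'(Z)$ be the limits of these
subspaces at $q=0$. Let $B\subset\cX_0$ be the set of points whose coordinate
vector $(u_\alpha)$ lies in $\overline W{}'(Z)$. Equivalently, $B$ is the
common zero set of the reductions of the integral sections of $\cL$ that
vanish on $Z'$.

\begin{definition}
A cell is \emph{active} if its component meets $B$. It is \emph{occupied} if
it contains $\sigma(z)$ for some $z\in Z$, that is, if a point of $Z'$
specializes into its component. Occupied cells are active. An active cell is
\emph{attached} if a chain of intersecting active cells joins it to an
occupied one. The \emph{hull} $\Omega(Z)\subset\ZZ^n$ is the set of vertices
of the unit cubes that contain attached cells.
\end{definition}

Note that $\Omega(Z)$ grows with $Z$. The following lemma is the source of
locality. Its proof adapts the Koszul complex proof of Skoda's theorem.

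\begin{lemma}\label{lem:hull}
We have $|\Omega(Z)|\le C\len Z$, and every vector in $\overline W(Z)$ is
supported on $\Omega(Z)$.
\end{lemma}

\begin{proof}
Points of $B$ on the components of pairwise disjoint cells give nonzero
vectors in $\overline W{}'(Z)$ with disjoint supports. So there are at most
$\len Z'$ pairwise disjoint active cells. This gives the bound, since each
cell meets boundedly many others.

For the second claim, base change $\cX$ to a ring $\CC[[\varpi]]$, with
$\varpi$ a root of $q$, over whose fraction field $Z$ is defined. Choose $n+1$
sections of $\cL$ that vanish on $Z'$ and whose reductions have common zero
set $B$. This is possible because $\dim\cX_0=n$. Let $\cY$ be their zero
scheme and let
\[
\cK=\big[\cO_\cX\to\cL^{\oplus(n+1)}\to\dots\to\cL^{n+1}\big]
\]
be their Koszul complex, ending in degree $0$. Write $B=B_1\sqcup B_2$, where
$B_1$ is the part lying on attached components. Both parts are closed. As
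$\cY$ is proper over a complete ring, it splits accordingly as
$\cY_1\sqcup\cY_2$, and $Z'\subset\cY_1$. The complex $\cK$ is exact off
$\cY$, so $\cK\cong\cK_1\oplus\cK_2$ in the derived category, with $\cK_i$
supported on $\cY_i$.

The terms of $\cK$ have no higher cohomology. So $\cK$ has no hypercohomology
in positive degrees, the map
\[
H^0(\cL^{n+1})\longrightarrow M:=\mathbb H^0(\cK_1)
\]
is onto, and $M/\varpi M=\mathbb H^0(\cK_1\otimes^{\mathbf L}\cO_{\cX_0})$.
The last group can be computed on any neighborhood of $B_1$ in $\cX_0$.

Let $\alpha\in(P\cap\ZZ^n)\setminus\Omega(Z)$. No attached cell contains
$\alpha$, so $e_\alpha$ vanishes on such a neighborhood, and its image lies in
$\varpi M$. Hence $e_\alpha-\varpi h$ maps to zero in $M$ for some
$h\in H^0(\cL^{n+1})$. In particular it vanishes on $\cY_1$, and so on $Z'$.
After averaging over $H$, the section $h$ is an integral combination of the
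$e_\beta$ with $\beta\in\ZZ^n$. Thus the coordinate $\alpha$ vanishes on
$\overline W(Z)$.
\end{proof}

\begin{remark}\label{rem:again}
The same proof applies with $T'$, $Z'$ and the $u_\alpha$ in place of $T$, $Z$
and the $e_\alpha$, after taking $(n+1)$-st roots once more. It shows that
$\overline W{}'(Z)$ is supported within distance $C\len Z$ of the occupied
cells.
\end{remark}

\subsection{Decomposition into templates}
For a finite set or tuple $x$ of distinct points, let $jx$ be the subscheme
defined by the $j$-th power of its ideal. By the hull of $x$ we now mean
$\Omega(3x)$. Choose $C_0$ such that it has at most $C_0|x|$ elements.

Call $x$ \emph{indecomposable} if it has no nontrivial partition into parts
with pairwise disjoint hulls. Every $x$ has a unique partition into
indecomposable parts with disjoint hulls, since a common refinement of two
partitions with disjoint hulls again has disjoint hulls. The hull of an
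indecomposable set is connected. Indeed, start from single points and
repeatedly merge two parts whose hulls meet. All hulls stay connected, because
every attached cell is joined to an occupied one.

\begin{definition}\label{def:weight}
Let $U_0\subset\CC^{P\cap\ZZ^n}$ be a general subspace of dimension $k+1$, and
let $U$ be the $K$-span of the polynomials $\sum c_\alpha e_\alpha$ with
$c\in U_0$. The \emph{weight} $w_{P,\phi}(\Omega,k)$ is the number of
solutions in $U$ whose set of nodes is indecomposable with hull $\Omega$. It
is $0$ if $k\ge\dim V_P$.
\end{definition}

Complex points are Zariski dense in the Grassmannian over $K$. So $U$ is
general, and it has $N^{P,k}$ solutions in all. From now on we always take
solutions in such a $U$.

\begin{proposition}\label{prop:product}
The weights do not depend on $U_0$. For pairwise disjoint templates
$(\Omega_a,k_a)$, the number of solutions with $k=\sum k_a$ nodes whose
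indecomposable parts have sizes $k_a$ and hulls $\Omega_a$ is
$\prod_aw_{P,\phi}(\Omega_a,k_a)$.
\end{proposition}

\begin{proof}
\emph{Step 1: components.} For a $k$-tuple $x$ of distinct points put
$r(x)=\dim W(2x)$. Call $x$ \emph{good} if $\dim W(x)=k$ and some $F\in V_P$
has a node at each $x_i$. Such pairs $([F],x)$ form a smooth variety $\Sigma$
of pure dimension $\dim\PP(V_P)-k$. Its fiber over a good $x$ is dense in a
linear space of codimension $r(x)$. Hence an irreducible closed set
$D\subset T^k$ with good general point $x$ satisfies
\begin{equation}\label{eq:dim}
\dim D\le r(x)-k .
\end{equation}
The components of $\Sigma$ correspond to those $D$ for which equality holds.
We call these $D$ \emph{regular}.

\emph{Step 2: specialization.} Let $D$ be regular. Choose a variety $\Gamma$,
projective over the $q$-line and birational over it to $D\times\mathbb A^1$,
on which the following are morphisms: the maps $x_i$ to $\cX/H$, and the maps
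$W(jy)$ and $W'(jy)$ to Grassmannians, for $j\le3$ and all subtuples $y$ of
$x$. The hulls of the subtuples are determined by the limit of $x$ in
$\Gamma_0$. They are constant on a dense open subset of each component $Y$ of
$\Gamma_0$.

The solutions with ordered nodes that belong to $D$ are the points of
$\Gamma_K$ at which $U\cap W(2x)^\perp\ne0$. This is a Schubert condition of
codimension $r(x)-k=\dim D$. By Kleiman's theorem, the solutions lie in any
prescribed dense open subset of $D$ and specialize to general points of the
components $Y$. The number of those specializing to $Y$ is
\begin{equation}\label{eq:chern}
m_Y\int_Yc\big(W(2x)^\vee\big),
\end{equation}
where $m_Y$ is the multiplicity of $Y$ in $\Gamma_0$. This proves the first
claim.

\emph{Step 3: products.} Fix a partition of the indices into parts of sizes
$k_a$, and write $x^a$ for the subtuples. Suppose that the spaces $W(3x^a)$
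are linearly independent. Then the $2$-jets of a section at the different
parts can be chosen independently. So $r(x)=\sum r(x^a)$, and $x$ is good if
and only if all $x^a$ are good.

Let $x\in D$ be a solution for which $x^a$ has hull $\Omega_a$. By
Lemma~\ref{lem:hull} the $W(3x^a)$ are independent, at $x$ and hence at the
general point of $D$. Let $D_a$ be the closures of the projections of $D$. By
\eqref{eq:dim},
\[
\dim D\le\sum\dim D_a\le\sum\big(r(x^a)-k_a\big)=\dim D .
\]
So the $D_a$ are regular and $D=\prod D_a$.

Conversely, take regular $D_a$ with models $\Gamma_a$. In the product of the
$\Gamma_a$ over the $q$-line, let $O$ be the open set where the $W(3x^a)$ are
independent. If $O$ is nonempty, then $\prod D_a$ is regular. On $O$ we have
$W(2x)=\bigoplus W(2x^a)$, so Step~2 applies there. By Lemma~\ref{lem:hull},
the solutions to be counted specialize into $O$. They therefore specialize to
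general points of those components $\prod Y_a$ for which the general point of
$Y_a$ is indecomposable with hull $\Omega_a$. Such a component lies entirely
in $O$, as supports can only shrink under specialization. Its multiplicity is
$\prod m_{Y_a}$, so its contribution \eqref{eq:chern} is the product of those
of the $Y_a$. Now sum over the $D_a$, the $Y_a$ and the partitions, and divide
by $k!$.
\end{proof}

Taking $w_P=w_{P,\phi}$ for the standard $\phi$, we obtain \eqref{eq:main}.

\subsection{Locality}

\begin{lemma}\label{lem:local}
There is $C_1\ge3$ with the following property. Suppose that $(P,\phi)$ and
$(P^*,\phi^*)$ agree within distance $C_1k$ of $\Omega$, and that each
polytope contains a lattice cube of side $3k$. Then
$w_{P,\phi}(\Omega,k)=w_{P^*,\phi^*}(\Omega,k)$.
\end{lemma}

\begin{proof}
Both spaces of polynomials separate $2$-jets at any $k$ points of $T$. So
$T^k$ is the only regular $D$ for either, and we may use one $\Gamma$ for
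both. Suppose that $x$ has hull $\Omega$ for one of the two pairs. A local
minimum of a convex function is global, so the tropical positions of the $x_i$
are the same for the other pair. By Lemma~\ref{lem:hull} and
Remark~\ref{rem:again}, the limits $\overline W(jy)$ and $\overline W{}'(jy)$
are supported in the common region for both pairs. Thus the coordinates of
least valuation of every functional lie in that region, and the limits agree.
Hence so do the hulls of all subtuples and the numbers \eqref{eq:chern}.
\end{proof}

Write $w_\phi(\Omega,k)$ for the weight in any $P$ that contains the
$C_1k$-neighborhood of $\Omega$. We call it the \emph{interior weight}. Call
$\phi$ \emph{$p$-periodic} if the second differences of all $\phi_\ell$ have
period $p$. Translation by $p\ZZ^n$ then changes $\phi$ by an affine function,
whose effect is undone by a translation of $T_K$. So $w_\phi$ is invariant
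under $p\ZZ^n$. The standard $\phi$ is $1$-periodic, which proves
Theorem~\ref{thm:main}(1).

For finite $\Lambda\subset\ZZ^n$, let $\cZ(\Lambda)$ be the right side of
\eqref{eq:main}, formed with the weights $w_\phi$ and the templates supported
in $\Lambda$. Let $\cZ^{<k}(\Lambda)$ be the same sum over templates of order
less than $k$. Put $Q_d=[0,d]^n\cap\ZZ^n$.

\begin{proposition}\label{prop:axioms}
For every height function $\phi$ and every $k$:
\begin{enumerate}
\item The interior weights of order $k$ are bounded independently of $\phi$.
\item On a given cube of side $a\ge1$, the function $\phi$ agrees with a
$p$-periodic height function, where $a<p\le Ca$.
\item $[t^k]\log\cZ(Q_d)=f_kd^n+O_k(d^{n-1})$.
\item $\limsup_{d\to\infty}d^{-n}\log\cZ^{<k}(Q_d)\le f(t)$ for $0<t\le t_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply Lemma~\ref{lem:bezout} to a cube of side $O(k)$. For (2),
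extend the second differences periodically.

For (3), recall that the coefficient of $t^k$ in the logarithm of a sum such
as \eqref{eq:main} is a sum over multisets of templates, of total order $k$,
with connected intersection graph. Compare $\cZ(Q_d)$ with $N^P(t)$ for
$P=[0,d]^n$. Multisets farther than $O(k)$ from the boundary contribute
equally to both. The remaining ones have bounded weights: by
Lemma~\ref{lem:local} we may replace $P$ by its intersection with a cube of
side $O(k)$. Finally $[t^k]\log N^P(t)=f_kd^n+O_k(d^{n-1})$, by
Theorem~\ref{thm:universal} for $(\PP^1)^n$.

For (4), note that $\cZ^{<k}(Q_d)\le N^P(t)$ for a cube $P$ of side $d+O(k)$,
and use Corollary~\ref{cor:cube}.
\end{proof}

\section{The Exponential Bound}\label{sec:bound}

\begin{proposition}\label{prop:interior}
We have $w_\phi(\Omega,k)\le C^k$ for all $\phi$, $\Omega$ and $k$.
\end{proposition}

The proof uses only Proposition~\ref{prop:axioms} and the nonnegativity of the
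weights. The idea is as follows. The templates of order less than $k$ produce
a free energy that agrees with $f$ to order $k$, and so almost equals $f$. As
$f$ is an upper bound, there is little room for the next templates, and they
are rare enough to be added in turn. We must make sure that the region of
convergence does not shrink to a point in the process.

\subsection{Two lemmas}
The first is a simple form of the convergence criterion for polymer
models~\cite{GK,KP}.

\begin{lemma}\label{lem:polymer}
Let $z(Y)\in\CC$ be given for the finite nonempty sets $Y\subset\ZZ^n$, with
\[
\sum_{Y\ni x}|z(Y)|\,2^{3^n|Y|}\le\eps\le\tfrac12\qquad\text{for all }x .
\]
Let $\Xi(\Lambda)$ be the sum of $\prod z(Y)$ over all families of pairwise
disjoint subsets of the finite set $\Lambda$. Then $\Xi(\Lambda)\ne0$ and
$|\Xi(\Lambda)/\Xi(\Lambda\setminus x)-1|\le\eps$. The same holds for families
of sets at pairwise distance greater than $1$.
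\end{lemma}

\begin{proof}
We have $\Xi(\Lambda)-\Xi(\Lambda\setminus x)=\sum_{x\in Y\subset\Lambda}
z(Y)\,\Xi(\Lambda\setminus Y^*)$, where $Y^*$ is $Y$ or its $1$-neighborhood.
By induction on $|\Lambda|$, we have
$|\Xi(\Lambda\setminus Y^*)|\le2^{|Y^*|}|\Xi(\Lambda\setminus x)|$.
\end{proof}

Let $\Delta(s)\subset\CC$ be the open disc with diameter $(-s/3,s)$.

\begin{lemma}\label{lem:discs}
Let $1\le s<s'\le2$.
\begin{enumerate}
\item If $g$ is holomorphic with $|g|\le M$ on $\Delta(s')$, and vanishes to
order at least $\nu$ at $0$, then $|g|\le Me^{-\nu(s'-s)/4}$ on
$\overline{\Delta(s)}$.
\item If $h$ is holomorphic near $\overline{\Delta(s)}$, real on the real
axis, and $|h'|,|h''|\le k/14$ on $\overline{\Delta(s)}$, then
$|t^ke^{h(t)}|\le s^ke^{h(s)}$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $2t/(s'+t)$ sends $\Delta(s')$ onto the unit disc and has modulus at
most $2s/(s+s')$ on $\overline{\Delta(s)}$. So (1) is Schwarz's lemma. For (2)
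put $a=s-\re t$. Then $|t-s|^2\le\frac43sa$, which gives
$|t|^2\le s^2-\frac23sa$ and $|t|\le se^{-a/6}$. By Taylor's formula,
$\re(h(t)-h(s))\le\frac k{14}(a+\frac12|t-s|^2)\le ka/6$.
\end{proof}

\subsection{Bunches}
We group templates by a rule of the kind introduced by Fr\"ohlich and
Spencer~\cite{FS}. Let $r$ be a large integer, depending only on $\cN$; the
constants $C$ and $c$ in the induction below do not depend on it. Put $r_0=0$
and $r_j=2^jr$ for $j\ge1$.

A finite set of pairwise disjoint templates has a support (the union), an
order $k$ (the sum) and a weight (the product). Its \emph{level} is the
largest $j$ with $r_j^2\le k$, and its \emph{halo} is the $r_j$-neighborhood
of its support. Two such sets, of levels $i\le j$, are \emph{compatible} if
their supports are at distance greater than $r_i$. A \emph{bunch} is a
nonempty such set with no nontrivial partition into pairwise compatible parts.
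Compatibility passes to subsets. So, as for hulls, every set of disjoint
templates splits uniquely into pairwise compatible bunches.

A bunch of order $k$ arises from single templates by repeatedly merging two
incompatible parts. Hence its halo is connected. At most $k/r_i^2$ merges
involve two parts of level at least $i\ge1$. Since $\sum_{i\ge1}1/r_i\le1$,
its support lies in a connected set with at most $(C_0+1)k$ elements.

Let $\cZ_j(\Lambda)$ be the sum of $\prod w_\phi(\gamma)t^{k(\gamma)}$ over
all sets of pairwise compatible bunches of level at most $j$ whose halos lie
in $\Lambda$. This is a polynomial in $t$. Put $\cZ_{-1}=1$ and
$\Xi_j=\cZ_j/\cZ_{j-1}$. Summing first over the lower levels, we get
\begin{equation}\label{eq:step}
\Xi_j(\Lambda)=\sum_S\frac{\cZ_{j-1}(\Lambda\setminus\supp S)}
{\cZ_{j-1}(\Lambda)}\prod_{\gamma\in S}w_\phi(\gamma)t^{k(\gamma)},
\end{equation}
where $S$ runs over the compatible sets of bunches of level exactly $j$ with
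halos in $\Lambda$.

As a formal series, $\log\cZ_j(\Lambda)$ is a sum over \emph{clusters} with
halos in $\Lambda$, with coefficients independent of $\Lambda$. A cluster is a
multiset of bunches with connected incompatibility graph. Using a spanning
tree of this graph, we see:
\begin{itemize}
\item[$(*)$] The supports in a cluster of total order $k$ lie in a connected
set with at most $(C_0+2)k$ elements. The union of the halos is connected and
lies within distance $\min(k,r_j)$ of that set.
\end{itemize}

\subsection{Proof of Proposition~\ref{prop:interior}}
Put $\eta_j=1/(10j^2)$ for $j\ge1$, and define $s_0=2$ and
$s_j=s_{j-1}-2\eta_j$. Then $s_j>1$ for all $j$. For large $r$ we have
$\eta_jr_j\ge\sqrt{r_j}$ for all $j\ge1$. We prove by induction on $j$:
\begin{itemize}
\item[$(H_j)$] For all $\phi$, all finite $\Lambda$ and all $x$, the function
$\Xi_j(\Lambda)$ is holomorphic without zeros on $\Delta(s_j)$, and there
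\[
|\log\Xi_j(\Lambda)-\log\Xi_j(\Lambda\setminus x)|\le2^{-j}/r .
\]
\end{itemize}

Replace $t$ by $\lambda t$, where $\lambda>0$ is small in terms of $r$. This
multiplies the weights of order $k$ by $\lambda^k$. We may thus assume that
$f$ is holomorphic with $|f|\le1$ on $\Delta(2)$ and that $t_0\ge2$. The
bunches of level $0$ are the templates of order less than $r_1^2$. So, for
small $\lambda$, Proposition~\ref{prop:axioms}(1) and Lemma~\ref{lem:polymer}
give $(H_0)$.

Now let $j\ge1$, assume $(H_i)$ for $i<j$, and put $s=s_{j-1}-\eta_j$.

\emph{Step 1: inserting one bunch.} Let $\gamma$ be a bunch of level $j$ and
order $k$, so that $k<4r_j^2$. For $\Lambda$ containing the halo of $\gamma$
put
\[
h_{\gamma,\Lambda}=\log\cZ_{j-1}(\Lambda\setminus\supp\gamma)
-\log\cZ_{j-1}(\Lambda),
\]
and write $h_\gamma$ when $\Lambda$ is the halo itself. By $(H_i)$, the
function $h_{\gamma,\Lambda}$ is a sum over $i<j$ of functions bounded by
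$C_0k2^{-i}/r$ on $\Delta(s_i)$. The boundary of $\Delta(s_i)$ is at distance
at least $\eta_{i+1}/3$ from $\Delta(s)$. So Cauchy's estimates give
$|h_\gamma'|,|h_\gamma''|\le Ck/r\le k/14$ on $\overline{\Delta(s)}$.

A cluster contributes to $h_{\gamma,\Lambda}-h_\gamma$ only if its halos both
meet $\supp\gamma$ and leave the halo of $\gamma$. By $(*)$ it then has order
at least $cr_j$. Lemma~\ref{lem:discs}(1) gives
\[
|h_{\gamma,\Lambda}-h_\gamma|\le Cr_j^2e^{-c\eta_jr_j}\le\log2
\qquad\text{on }\overline{\Delta(s)} .
\]
Define
\[
b(\gamma)=w_\phi(\gamma)\,s^ke^{h_\gamma(s)} .
\]
In the term of $S$ in \eqref{eq:step}, remove the supports one at a time. Each
halo avoids the other supports, so the estimates above apply at every stage.
With Lemma~\ref{lem:discs}(2), we find that this term has modulus at most
$\prod_{\gamma\in S}2b(\gamma)$ on $\Delta(s)$, and is at least
$\prod_{\gamma\in S}(b(\gamma)/2)$ at $t=s$.

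\emph{Step 2: bunches of level $j$ are rare.} Fix $x\in\ZZ^n$, and let $\beta$
be the sum of $b(\gamma)$ over the bunches of level $j$ whose support contains
$x$. We claim that
\begin{equation}\label{eq:rare}
2\beta\,r_j^n\le\log2 .
\end{equation}
By Lemma~\ref{lem:local}, $\beta$ depends only on the restriction of $\phi$ to
a cube of side $O(r_j^2)$ that contains all the halos. By
Proposition~\ref{prop:axioms}(2) we may therefore assume that $\phi$ is
$p$-periodic, where $p=O(r_j^2)$ exceeds the side of that cube. Choose at most
one such bunch at each translate of $x$ by $p\ZZ^n$. All terms of
\eqref{eq:step} are nonnegative at $t=s$, so there
\[
\log\cZ_j(Q_d)\ge\log\cZ_{j-1}(Q_d)+(1+o(1))(d/p)^n\log(1+\beta/2).
\]
The left side is at most $(f(s)+o(1))d^n$ by
Proposition~\ref{prop:axioms}(4).

The functions $|Q_d|^{-1}\log\cZ_{j-1}(Q_d)$ are bounded by $1$ on
$\Delta(s_{j-1})$, so a subsequence converges to a holomorphic function $g$.
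In orders below $r_j^2$, the series $\log\cZ_{j-1}(Q_d)$ and $\log\cZ(Q_d)$
differ only by clusters near the boundary. By
Proposition~\ref{prop:axioms}(1) and (3), $f-g$ thus vanishes to order
$r_j^2$. Lemma~\ref{lem:discs}(1) now gives
\[
\log(1+\beta/2)\le p^n\big(f(s)-g(s)\big)\le2p^ne^{-\eta_jr_j^2/4},
\]
which implies \eqref{eq:rare} for large $r$.

\emph{Step 3: adding level $j$.} Tile $\ZZ^n$ by \emph{blocks}, translates of
$\{1,\dots,r_j\}^n$, and index them by $\ZZ^n$. Fix $\phi$ and $\Lambda$. For
a finite set $Y$ of blocks, let $\Lambda_Y$ be the part of $\Lambda$ that they
cover, and put
\[
\zeta(Y)=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}\,\Xi_j(\Lambda_{Y'}),
\qquad\text{so that}\qquad
\Xi_j(\Lambda_Y)=\sum_{Y'\subset Y}\zeta(Y').
\]
By Step~1 and \eqref{eq:rare}, $|\Xi_j(\Lambda_Y)|\le2^{|Y|}$ on $\Delta(s)$.
Hence $|\zeta(Y)|\le3^{|Y|}$ there.

Formally, $\Xi_j(\Lambda)$ is the exponential of the sum over the clusters
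that contain a bunch of level $j$. In the expansion of this exponential,
$\zeta(Y)$ collects the terms whose halos meet exactly the blocks in $Y$. By
$(*)$, the halos of such a cluster, of order $k\ge r_j^2$, meet a connected
set of at most $Ck/r_j$ blocks. It follows that $\zeta$ is multiplicative over
the connected components of $Y$, and that $\zeta(Y)$ vanishes to order at
least $cr_j|Y|$. By Lemma~\ref{lem:discs}(1),
\[
|\zeta(Y)|\le\big(3e^{-c\eta_jr_j}\big)^{|Y|}\qquad\text{on }\Delta(s_j).
\]
At most $C^a$ connected sets of size $a$ contain a given block. So, for large
$r$, the second case of Lemma~\ref{lem:polymer} applies with $\eps=1/(4r_j)$,
where $z=\zeta$ on connected sets and $z=0$ otherwise. Thus $\Xi_j(\Lambda)$
has no zeros on $\Delta(s_j)$, and removing a block changes its logarithm by
at most $1/(2r_j)$. The sets $\Lambda$ and $\Lambda\setminus x$ become equal
when the block of $x$ is removed. This proves $(H_j)$ and completes the
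induction.

Finally, a single template $\gamma$ of level $j\ge1$ is a bunch. It has
$b(\gamma)\le1$ by \eqref{eq:rare}, while $s>1$ and $|h_\gamma(s)|\le C_0k$.
So its rescaled weight is at most $e^{C_0k}$. Templates of level $0$ are
covered by Proposition~\ref{prop:axioms}(1). \qed

\subsection{Templates at the boundary}
Say that a point $z$ \emph{lies over} $\Omega\subset\ZZ^n$ if $\sigma(z)$ is
contained in a unit cube with a vertex in $\Omega$. The following local form
of B\'ezout's theorem holds whatever the shape of $\Omega$.

\begin{theorem}\label{thm:localbezout}
For all $P$, $\phi$, $k$ and all finite $\Omega\subset\ZZ^n$, at most
$C^ke^{|\Omega|}$ solutions with $k$ nodes have all their nodes over $\Omega$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:interior} there is $t_1>0$ such that, for all height
functions, the sum of $w_\phi(\gamma)t_1^{k(\gamma)}$ over the templates
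containing a given point is at most $1$.

Write the facet inequalities of $P$ as $\pm\ell\le a$, and put
$\psi=m(n+1)\sum\max(0,\pm\ell-a)$. Then $\psi$ vanishes on $P$ and is
positive outside, and $\phi_\nu=\phi+\nu\psi$ is a height function for every
integer $\nu\ge0$. Let $P^+$ be a cube containing the
$(C_0+C_1+2)k$-neighborhood of $P$. Choose a $(k+1)$-dimensional subspace of
$\CC^{P^+\cap\ZZ^n}$ that is general for all $\phi_\nu$ and projects to a
general $U_0$ for $P$.

As $\nu\to\infty$, the coefficients of the monomials outside $P$ tend to $0$
in $K$. So for large $\nu$ the solutions for $(P,\phi)$ persist as distinct
solutions for $(P^+,\phi_\nu)$, and their nodes keep their valuations and
their tropical positions. If all the nodes lie over $\Omega$, then every
template of the new solution meets $\Omega$. These templates have their
interior weights, by the choice of $P^+$. By Proposition~\ref{prop:product},
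the number of such solutions is at most
\[
t_1^{-k}\prod_{\supp\gamma\cap\Omega\ne\emptyset}
\big(1+w_{\phi_\nu}(\gamma)t_1^{k(\gamma)}\big)\le t_1^{-k}e^{|\Omega|}.
\qedhere
\]
\end{proof}

The nodes of a solution with hull $\Omega$ lie over $\Omega$, and
$|\Omega|\le C_0k$. This proves Theorem~\ref{thm:main}(2).

\section{Properties of Severi Degrees}\label{sec:properties}

\subsection{Zeros and convergence}

\begin{proof}[Proof of Theorem~\ref{thm:zerofree}]
At most $C^k$ templates of order $k$ contain a given point, and each has
weight at most $C^k$. So, for any $0<\eps\le\frac12$, Lemma~\ref{lem:polymer}
applies to \eqref{eq:main} on a disc that depends only on $\eps$ and $\cN$.
The templates of nonzero weight are supported on vertices of unit cubes that
contain a cell of $P$. There are at most $C\vol(P)$ such vertices. Removing
them one at a time gives $N^P(t)\ne0$ and $|\log N^P(t)|\le2\eps C\vol(P)$.
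\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The Chern numbers of pairs $(X,L)$, with $X$ a product of projective spaces,
span the space of all vectors of Chern numbers~\cite{LP}. They are polynomial
in $L$, so we may restrict to ample $L$. It is therefore enough to prove that
$\log\sum\tN^\delta(X,L)t^\delta$ converges for each such pair.

Let $P$ be the polytope of $(X,L)$, and let $a_k(d)$ be the coefficient of
$t^k$ in the same series for $(X,L^{\otimes d})$. It is a polynomial in $d$ of
degree at most $n$. For $d\ge(n+1)k$ it equals $[t^k]\log N^{dP}(t)$, so
$|a_k(d)|\le\vol(dP)R^{-k}$ by Theorem~\ref{thm:zerofree}. Interpolating from
$n+1$ consecutive values of $d$, we get $a_k(1)=O(k^{2n}R^{-k})$.
\end{proof}

\subsection{Distribution of the nodes}
We use the standard height function. For each node $z$, choose any point
$\alpha(z)$ of its tropical position $\sigma(z)$.

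\begin{corollary}\label{cor:equi}
For every $n$-dimensional lattice polytope $P$ there is $\rho_0>0$ with the
following property. Let $d\to\infty$ and
$\delta/\vol(dP)\to\rho\in(0,\rho_0)$, and let $\tau$ be the small solution of
$\tau f'(\tau)=\rho$. Then:
\begin{enumerate}
\item $\vol(dP)^{-1}\log N^{dP,\delta}\to f(\tau)-\rho\log\tau$.
\item Let $\chi\colon\RR^n\to[-1,1]$ be continuous, with mean $\bar\chi$ over
$P$, and let $\eta>0$. The proportion of solutions $([F],Z)$ with
\[
\Big|\frac1\delta\sum_{z\in Z}\chi\big(\alpha(z)/d\big)-\bar\chi\Big|\ge\eta
\]
is exponentially small in $d^n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $v=\vol(dP)$. For a template $\gamma=(\Omega,k)$, let $\chi_\gamma$ be the
maximum of $\chi(\,\cdot\,/d)$ within distance $1$ of $\Omega$ in $\RR^n$. For
$0\le\eps\le1$, let $N_\eps(t)$ be the sum \eqref{eq:main} for $dP$ with each
weight multiplied by $e^{\eps k\chi_\gamma}$. As in the proof of
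Theorem~\ref{thm:zerofree}, $v^{-1}\log N_\eps$ is bounded on a fixed disc. By
Theorem~\ref{thm:main} and Proposition~\ref{prop:axioms}(3), its coefficient
of $t^k$ tends to $f_k$ times the mean of $e^{\eps k\chi}$ over $P$. So, on a
smaller disc,
\begin{equation}\label{eq:limit}
v^{-1}\log N_\eps(t)\longrightarrow
\frac1{\vol(P)}\int_Pf\big(te^{\eps\chi}\big)\qquad\text{uniformly.}
\end{equation}

Take $\eps=0$ and $g=v^{-1}\log N^{dP}$, and choose $\tau_d\to\tau$ with
$\tau_dg'(\tau_d)=\delta/v$. For small $\rho$, \eqref{eq:circle} shows that
$\re g$ has a unique maximum on the circle $|t|=\tau_d$, at $\tau_d$, and that
it is nondegenerate uniformly in $d$. The saddle point method, applied to
Cauchy's integral, gives
$N^{dP,\delta}\asymp v^{-1/2}e^{vg(\tau_d)}\tau_d^{-\delta}$. This proves (1).

By Proposition~\ref{prop:product}, the number of solutions with
$\sum\chi(\alpha(z)/d)\ge\delta(\bar\chi+\eta)$ is at most
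$N_\eps(\tau)\,\tau^{-\delta}e^{-\eps\delta(\bar\chi+\eta)}$. At $t=\tau$ the
limit in \eqref{eq:limit} is $f(\tau)+\eps\rho\bar\chi+O(\eps^2)$. So the
proportion of these solutions is at most
$\exp\big(v(-\eps\rho\eta+O(\eps^2)+o(1))\big)$. Choose $\eps$ small, and
repeat the argument with $-\chi$.
\end{proof}

\end{document}
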